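# Zero-cycles over $p$-adic fields: finiteness up to an exponent depending only on the dimension

Claude

*Autonomous unpublished manuscript*

**Contents.** Introduction · 1. Bounded projections · 2. Local alterations of bounded degree · 3. A lifting lemma · 4. Regular charts for integral points · 5. A moving lemma · 6. Points of bounded ramification · 7. Proof of main theorem · 8. Applications of main theorem

## Introduction

Let $k$ be a finite extension of $\mathbb Q_p$, and let $V$ be a smooth projective geometrically integral $k$-variety of dimension $d\ge1$. Write $A_0(V)\subset \mathrm{CH}_0(V)$ for the group of zero-cycle classes of degree zero, and put
$$T(V):=\mathrm{Ker}\big(A_0(V)\to \mathrm{Alb}_V(k)\big).$$
The following conjecture goes back to Colliot-Thélène [CT1]; see also [RS] and [SS].

**Conjecture 0.1.** *$T(V)$ is the direct sum of a divisible group and a finite group.*

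Away from $p$ the problem is settled. Saito and Sato [SS] proved that $A_0(V)$ is the direct sum of a finite group and a group divisible by all integers prime to $p$, provided that $V$ has a regular projective model whose reduced special fibre has simple normal crossings. Colliot-Thélène [CT3] removed this hypothesis by means of Gabber's alterations.

These theorems give no information on $T(V)/p$. The $p$-part has been obtained for special varieties, such as certain products of curves ([RS], [GL]) and varieties with good separably rationally connected reduction [KS]. See [Lü] for an approach through the $p$-adic cycle map.

In this paper we treat the $p$-part for all varieties, with no assumption on models or on the reduction.

**Theorem 0.2.** *For each $d$ there is an integer $N_d\ge 1$ such that, for all $p$, all $k$ and all $V$ of dimension $d$,*
$$T(V)=D\oplus\Phi\oplus\Psi ,$$
*where $D$ is divisible, $\Phi$ is finite, and $\Psi$ is a $p$-primary group killed by $N_d$. Conjecture 0.1 holds for $V$ if $p\nmid N_d$, and also if $p>((d+2)!)^{d+1}$.*

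Thus in each dimension the conjecture holds for all but finitely many residue characteristics. For the remaining primes and $d\ge3$ we do not prove that $\Psi$ is finite, and to this extent we fall short of the full conjecture.

**Corollary 0.3.** *The group $N_d\cdot(\mathrm{CH}_0(V)/n)$ is finite for every $n\geq 1$. If $V$ is rationally connected, then $N_d\cdot A_0(V)$ is finite. For $p>((d+2)!)^{d+1}$, both statements hold without the factor $N_d$.*

We deduce these results from a statement about the integral Chow group. Let $\mathrm{CH}_0(V)_{\le\delta}$ be the subgroup generated by the closed points of degree at most $\delta$.

**Theorem 0.4 (Main theorem).** *For each $d$ there is an integer $N_d\ge1$ such that, for all $p$, all $k$ and all $V$ of dimension $d$, there exists $\delta$ with*
$$N_d\cdot \mathrm{CH}_0(V)\subset \mathrm{CH}_0(V)_{\le\delta}.$$
*If $p>((d+2)!)^{d+1}$, then $N_d$ may be replaced by an integer prime to $p$.*

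The proof rests on three ingredients.

The first is a uniformization theorem in characteristic $p$. A valuation can be uniformized after an extension whose local degree is bounded in terms of the dimension, whatever $p$ is (§§1–2). The idea that a suitable finite projection can be controlled in terms of the dimension alone comes from [JS], where a proof of resolution of singularities in large characteristic is sketched. We use no result of [JS], and we claim no priority for the counting argument in §1. To cover all $p$ we also bound the wild part of the discriminant, by a Frobenius argument in the style of Keeler [Ke]. We then apply de Jong's method [dJ] to a bounded family of curves.

The second is a transfer to mixed characteristic which preserves the dimension (§§3–4). It uses ultraproducts of close local fields (cf. [De]) and the results of Gabber and Ramero on differentials of valuation rings. Together with a moving lemma (§5; cf. [GLL]), it reduces Theorem 0.4 to points of bounded ramification index.

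The third lowers the residue degree of such points by means of Weil's estimates (§6). This step is modelled on Deligne's argument in [EK].

Throughout, $O_k$ is the ring of integers of $k$, $\pi$ is a uniformizer, and $\mathbb F$ is the residue field. For $L/k$ finite and $y\in V(L)$, we write $[y]\in\mathrm{CH}_0(V)$ for the push-forward of $[\mathrm{Spec}\,L]$. We let $\mathrm R_e(V)\subset \mathrm{CH}_0(V)$ be the subgroup generated by the closed points whose residue field has ramification index $\le e$ over $k$.

We use *Newton's lemma* in the following form. Let $\mathfrak a$ be a proper ideal of a henselian local ring. Let $\varphi_1,\dots,\varphi_r$ be polynomials over this ring, and let $\Delta$ be an $r\times r$ minor of their Jacobian matrix. If all $\varphi_i(a)$ lie in $\Delta(a)^2\mathfrak a$, then the $\varphi_i$ have a common zero congruent to $a$ modulo $\Delta(a)\mathfrak a$.

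## 1. Bounded projections

In §§1–2, $F$ is an infinite perfect field of characteristic $p$, and $(\mathcal V,v)$ is a henselian valuation ring which contains $F$ and has residue field $F$. Local subrings of $\mathcal V$ are understood to be dominated by $\mathcal V$. We write $F\{u_1,\dots,u_n\}$ for the henselization of a polynomial ring at the origin, and $\mathrm{ord}$ for the order of vanishing there. Put
$$B:=(n+2)\,n!,\qquad C:=n(B+3),\qquad b_n:=B^2(B+C)+B.$$

**Proposition 1.1.** *Let $A\subset\mathcal V$ be a finitely generated $F$-algebra of dimension $n\ge2$, and let $0\ne f\in A$. There are local subrings $\Lambda=F\{u_1,\dots,u_n\}\subset R\subset\mathcal V$ and elements $z\in R$, $g\in\Lambda$ with the following properties.*

1. *$R$ contains $A$ and is the integral closure of $\Lambda$ in $\mathrm{Frac}(\Lambda)(z)$. The minimal polynomial $h$ of $z$ has degree $\le B$.*
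2. *We have $\mathrm{ord}(g)\le b_n$, the discriminant of $h$ divides $g$, and $f$ divides a power of $g$ in $R$.*

*Proof.* **Step 1: a chain of models.** Put $K=\mathrm{Frac}(A)$. Fix generators of $A$, and let $A_m$ be the span of the monomials of degree $\le m$ in them. Then $\dim A_m=\delta m^n/n!+O(m^{n-1})$, where $\delta$ is the degree of the projective closure of $\mathrm{Spec}\,A$.

As the residue field is $F$, the valuation takes exactly $\dim A_m$ values $\gamma_1<\gamma_2<\cdots$ on $A_m\smallsetminus 0$. Put $W_i=\{w\in A_m: v(w)\ge\gamma_i\}$ and write $W_i=Fs_i\oplus W_{i+1}$. Call $i$ *good* if $s_i$ can be chosen in $A_{m-1}$, and in that case choose it so. There are $\dim A_{m-1}$ good indices. Let $r$ be the largest.

For $i\le r$ we have $W_i\supset s_rA_1$, so $W_i$ defines a birational map onto a projective variety $X_i$. Let $\bar X_i$ be its normalization and $H_i$ the hyperplane class. The centre $P$ of $v$ on $X_i$ is the rational point whose ideal $\mathfrak m$ is generated by $W_{i+1}/s_i$. If $i$ is good, then $A\subset\mathcal O_{X_i,P}$.

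For a divisorial valuation $E$ of $K/F$, put $\deg_iE=(H_i^{n-1}\cdot E)$, computed on a sufficiently high model. This number is nonzero exactly when $E$ is a divisor on $\bar X_i$. For $0\neq\eta\in\Omega^n_{K/F}$ define
$$d_i=(H_i^n),\qquad \kappa_i=\sum_E \mathrm{ord}_E(\eta)\deg_iE,\qquad \beta_i=\sum_{\mathrm{ord}_E(f)>0}\deg_iE .$$
The number $\kappa_i$ does not depend on $\eta$. Put
$$\Theta_i=\kappa_i+\beta_i+(n+2)d_i.$$
Since $X_1$ is the $m$-th Veronese image of a fixed variety, $\Theta_1=(n+2)\delta m^n+O(m^{n-1})$. Now take $\eta=dw_1\wedge\dots\wedge dw_n$, for a separating transcendence basis $w_1,\dots,w_n\in W_r/s_r$. Its poles are bounded by $(n+1)H_r$, so $\Theta_r\ge0$.

**Step 2: passing from $i$ to $i+1$.** Fix $i<r$. On the normalized blow-up of $X_i$ at $P$ we have $H_{i+1}=H_i-\mathcal E$, where $\mathcal E=\sum m_EE$ is the exceptional divisor. Let $e$ be the multiplicity of $X_i$ at $P$. For a prime divisor $D$ on $\bar X_i$, let $\mu(D)\geq 0$ be the multiplicity of $\mathfrak m$ on the stalk at $P$ of the direct image of $\mathcal O_D$. Extend $\mu$ linearly. By [Fu, §4.3],
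$$d_i-d_{i+1}=e=\sum_{E\subset\mathcal E}m_E\deg_{i+1}E,\qquad \deg_iD-\deg_{i+1}D=\mu(D).\tag{1.1}$$

Let $\bar O$ be the normalization of the henselization of $\mathcal O_{X_i,P}$. It is a finite product of henselian normal local domains. Let $Y\to\mathrm{Spec}\,\bar O$ be the normalized blow-up of $\mathfrak m$, and let $\mathfrak O$ be the semi-local ring of $Y$ at the generic points of $\mathcal E$.

Let $\mathfrak q\subset\bar O$ be the ideal generated by a minimal reduction of $\mathfrak m$, and let $u_1,\dots,u_n$ be *any* generators of $\mathfrak q$. Then $\bar O$ is finite of rank $e$ over $\Lambda=F\{u_1,\dots,u_n\}$. The $u_j$ define a finite morphism $\phi:Y\to\mathbb P^{n-1}_\Lambda$ with $\phi^*\mathcal O(1)=\mathcal O(-\mathcal E)$. Its image is the blow-up of the closed point of $\mathrm{Spec}\,\Lambda$. Hence $\mathfrak O$ is finite over the discrete valuation ring $\mathfrak o$ of $\mathrm{ord}$, and $u_1\mathfrak O=\mathfrak m\mathfrak O$.

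Let $\omega_Y$ be the reflexive hull of $\Omega^n_{Y/F}$, and put $\mathcal M=H^0(Y,\omega_Y(-n\mathcal E))$.

*Claim. $\mathcal M$ generates $\omega_Y(-n\mathcal E)\otimes\mathfrak O$ as an $\mathfrak o$-module.*

Let $\mathrm{Fr}$ be the absolute Frobenius, and put $\mathcal F=\phi_*(\mathrm{Fr}^a_*\omega_Y)(n)$. For $1\le j\le n-1$ and $a\gg0$, Serre vanishing gives
$$H^j(\mathbb P^{n-1}_\Lambda,\mathcal F(-j))=H^j\big(Y,\omega_Y(-p^a(n-j)\mathcal E)\big)=0 .$$
So $\mathcal F$ is $0$-regular, and therefore globally generated. The Cartier operator $\mathrm{Fr}^a_*\omega_Y\to\omega_Y$ is surjective in codimension one. The claim follows by taking stalks at the generic point of the closed fibre of $\mathbb P^{n-1}_\Lambda$.

By flat base change, $\mathcal M$ has generators in $\Omega^n_{K/F}$. A general $F$-linear combination $\eta$ of them has $\mathrm{ord}_E(\eta)=nm_E$ for all $E\subset\mathcal E$. Its divisor $D_\eta$ is effective on $\mathrm{Spec}\,\bar O$. Let $D_f$ be the reduced divisor of zeros of $f$. By (1.1),
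$$\kappa_i-\kappa_{i+1}=\mu(D_\eta)-ne,\qquad \beta_i-\beta_{i+1}\ge\mu(D_f)-e .$$
Therefore
$$\Theta_i-\Theta_{i+1}\ \ge\ \mu(D_\eta)+\mu(D_f)+e\ >\ 0 .$$
These differences add up to at most $\Theta_1$, and $\Theta_1/(\dim A_{m-1}-1)$ tends to $B$ as $m\to\infty$. So for large $m$ there is a good index $i<r$ with
$$\mu(D_\eta)+\mu(D_f)+e\le B .$$
We fix this index.

For an effective divisor $D$ on $\mathrm{Spec}\,\bar O$, let $a_D\in\Lambda$ be an equation of its push-forward. Then $\mathrm{ord}(a_D)=\mu(D)$, since $\mathfrak q$ is a reduction of $\mathfrak m\bar O$. Moreover $\mathrm{div}(a_D)\ge D$. In particular $a_{D_\eta}\mathcal M/\eta\subset\bar O$, and the claim gives
$$u_1^B\,\mathfrak O\subset\mathfrak o\cdot\bar O .\tag{1.2}$$
This holds for every choice of generators $u_1,\dots,u_n$ of $\mathfrak q$.

**Step 3: choice of the projection.** The $\mathfrak O$-module $\Omega=\Omega^1_{\mathfrak O/F}$ is free of rank $n$. Let $\Omega'$ be the submodule generated by the $dw$ with $w\in\mathfrak q^2$. For $w\in\bar O$ we have $u_1^2dw=d(u_1^2w)-w\,d(u_1^2)\in\Omega'$. It follows that $d\mathfrak o\subset u_1^{-3}\Omega'$, and then (1.2) gives $u_1^{B+3}\Omega\subset\Omega'$.

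Choose finitely many $w_l\in\mathfrak q^2$ whose differentials generate $\Omega'$. Replace $u_j$ by $u_j+\sum_l\lambda_{jl}w_l$ with general $\lambda_{jl}\in F$, and change $\Lambda$ and $\mathfrak o$ accordingly. The new elements still generate $\mathfrak q$. As a polynomial in the $\lambda_{jl}$, the form $du_1\wedge\dots\wedge du_n$ has all the $dw_{l_1}\wedge\dots\wedge dw_{l_n}$ among its coefficients. Its order along each $E\subset\mathcal E$ is thus at most $Cm_E$. Hence $u_1^C$ kills $\Omega^1_{\mathfrak O/\mathfrak o}$. In particular $\bar O/\Lambda$ is generically étale.

Extend $\mathrm{ord}$ to an algebraic closure of $\mathrm{Frac}(\Lambda)$, with valuation ring $\bar{\mathfrak o}$. Let $\sigma\neq\tau$ be two $\mathfrak o$-homomorphisms $\mathfrak O\to\bar{\mathfrak o}$. The values of $\sigma-\tau$ generate a principal ideal $(c)\ne0$, and $\sigma-\tau$ induces an $\mathfrak o$-derivation $\mathfrak O\to(c)/(c^2)$. Hence $\mathrm{ord}(c)\le C$. By (1.2), some $z\in\bar O$ satisfies $\mathrm{ord}(\sigma z-\tau z)\le B+C$. A general $F$-linear combination of such elements satisfies this for all pairs $(\sigma,\tau)$ at once.

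Let $R$ be the factor of $\bar O$ belonging to the centre of $v$ on $\bar X_i$. It maps to $\mathcal V$, and the map is injective because $R$ is a domain algebraic over $A$. The image of $z$ generates $\mathrm{Frac}(R)$ over $\mathrm{Frac}(\Lambda)$, and its discriminant has order $\le B^2(B+C)$. We take for $g$ the product of this discriminant and $a_{D_f}$. ∎

## 2. Local alterations of bounded degree

The notation is that of §1. By an *extension of $\mathcal V$ of degree $c$* we mean the valuation ring $\mathcal V'$ of a field extension of $\mathrm{Frac}(\mathcal V)$ of degree $c$. It is henselian, and its residue field $F'$ lifts uniquely to a subfield containing $F$. A *monomial* in $F'\{t_1,\dots,t_n\}$ is a product of powers of the $t_j$ and a unit.

**Theorem 2.1.** *For each $n$ there is an integer $c_n$, independent of $p$, $F$ and $\mathcal V$, with the following property. Let $A\subset\mathcal V$ be a finitely generated $F$-algebra of dimension $n$, and let $0\ne f\in A$. Then there are an extension $\mathcal V'$ of degree $\le c_n$ and a local subring $F'\{t_1,\dots,t_n\}\subset\mathcal V'$ which contains $A$ and in which $f$ is a monomial. If $p>b_n$, the degree can be taken prime to $p$.*

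We use de Jong's theorem on curves ([dJ, Theorem 2.4]; see also [Te]). Let $X\to H$ be a projective morphism of integral schemes of finite type over $\mathbb Z$ whose generic fibre is a geometrically integral curve. Let $\Sigma$ be a finite set of closed points of that curve. After an alteration of $H$, there is a projective semistable curve over $H$, with smooth generic fibre, which maps birationally onto the strict transform of $X$. Moreover the preimage of $\Sigma$ lies on disjoint sections through the smooth locus.

**Lemma 2.2.** *For each $b$ there is an integer $c$ with the following property. Let $\mathcal V_1$ be a valuation ring with fraction field $K_1$. Let $h\in\mathcal V_1[U,Z]$ be monic in $Z$ and let $g\in\mathcal V_1[U]$ be monic, both of degree $\le b$ in each variable. Then there is an extension $K_2/K_1$ of degree $\le c$ such that, for each valuation ring $\mathcal V_2$ of $K_2$ above $\mathcal V_1$, every reduced irreducible component of $\{h=0\}_{K_2}$ is birational to the generic fibre of a projective semistable curve $\mathcal C/\mathcal V_2$ for which:*

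1. *the generic fibre is smooth;*
2. *$(U,Z)$ extends to a morphism $\mathcal C\to\mathbb P^2$;*
3. *the zeros of $g$ on the generic fibre lie on disjoint sections through the smooth locus.*

*Proof.* The pairs $(h,g)$ are parametrized by a finite union $H$ of affine spaces over $\mathbb Z$. Let $H_1\subset H$ be integral and closed. Apply de Jong's theorem to the reduced components of the geometric generic curve over $H_1$. We get an alteration $H_2\to H_1$ and semistable curves over $H_2$, with sections and maps to $\mathbb P^2$, which have the required properties at the generic point. These properties persist above a dense open subset $H_1^\circ\subset H_1$, over which we may assume that $H_2$ is finite.

By noetherian induction, finitely many sets $H_1^\circ$ cover $H$. Let $c$ bound the degrees of the fibres of the corresponding finite maps. If $(h,g)\in H_1^\circ(K_1)$, lift this point to $H_2(K_2)$ with $[K_2:K_1]\le c$. The lift extends to $\mathcal V_2$ by properness, and we pull back the curves. ∎

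*Proof of Theorem 2.1.* For $n\le1$ it suffices to normalize and henselize. Let $n\ge2$, argue by induction, and apply Proposition 1.1.

**Step 1: reduction to a plane curve.** Make a general linear change of the $u_j$, and put $u=u_n$ and $\Lambda'=F\{u_1,\dots,u_{n-1}\}$. By Weierstrass preparation for algebraic power series, we may assume that $g\in\Lambda'[u]$ is monic of degree $\le b_n$. Weierstrass division gives $h_1\in\Lambda'[u,Z]$, monic in $Z$ and of degree $\le 2b_n$ in each variable, with $h_1\equiv h \bmod ug^2$.

Since $h'(z)$ divides $g$ in $R$, Newton's lemma gives a root $z_1\in R$ of $h_1$ with $z_1\equiv z\bmod ug$. The differences of the conjugates of $z$ divide $g$, so the corresponding conjugates of $z_1$ are distinct. Hence $R$ is the normalization of $\Lambda[z_1]$.

**Step 2: uniformization of the base.** Apply Lemma 2.2 to $(h_1,g)$ over $K_1=\mathrm{Frac}(\Lambda')$, and replace $\mathcal V$ by an extension of degree $\le c$ whose fraction field contains $K_2$. The point $(u,z_1)$ is a generic point of $\{h_1=0\}_{K_2}$. Let $\mathcal C$ be the corresponding semistable curve.

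The curve, its sections and its map to $\mathbb P^2$ descend to a finitely generated subalgebra $A_1\subset\mathcal V$ of dimension $n-1$ containing $u_1,\dots,u_{n-1}$. Choose $0\ne f_1\in A_1$ such that, over $A_1[1/f_1]$, the curve is smooth and the zeros of $g$ lie on the sections. By induction, after an extension of degree $\le c_{n-1}$, we have $A_1\subset S_1=F'\{t_1,\dots,t_{n-1}\}$, and $f_1$ is a monomial in $S_1$.

By properness $(u,z_1)$ extends to a $\mathcal V$-point of $\mathcal C_{S_1}$. Let $S\subset\mathcal V$ be the henselian local ring of $\mathcal C_{S_1}$ at its centre. This ring is normal and contains $u_1,\dots,u_n,z_1$. Therefore it contains $R$, and hence $A$.

If the centre is a smooth point of its fibre, then $S=F'\{t_1,\dots,t_{n-1},x\}$. We choose $x$ to define the section through the centre, if there is one. Then $f$ divides a power of $f_1x$, and we are done.

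**Step 3: the case of a node.** After an extension of degree $\le 2$, the ring $S$ is the henselization of $S_1[x,y]/(xy-a)$. Both $a$ and $f$ divide a power of $f_1$. Choose a monomial $a_0$ dividing $a$, maximal for divisibility subject to $v(a_0)\le v(x)$, and put $x'=x/a_0$.

If $x'$ is a unit with residue $\lambda$, then $S\subset F'\{t_1,\dots,t_{n-1},x'-\lambda\}$. Otherwise some variable, say $t_1$, divides $a/a_0$, and $0<v(x')<v(t_1)$. Then $S\subset F'\{t_1/x',t_2,\dots,t_{n-1},x'\}$. In both cases $f_1$ is a monomial, and hence so is $f$. This proves the first assertion.

**Step 4: the case $p>b_n$** (cf. [BP]). Instead of using Lemma 2.2, adjoin the roots of $g$ one at a time. Let $\mathcal C$ be the stable model of the $u$-line marked by these roots and $0,1,\infty$. It exists without further extension. Steps 2 and 3 give a ring $F'\{t_1,\dots,t_n\}\supset\Lambda$ in which $g$ is a monomial.

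The polynomial $h$ has degree $\le B<p$, and its discriminant divides $g$. By Abhyankar's lemma, $z$ generates an unramified extension once we adjoin $B!$-th roots of the $t_j$. So $z$, and with it $R$, lies in $F''\{t_1^{1/B!},\dots,t_n^{1/B!}\}$, where $F''$ is the new residue field. All extensions used here have bounded degree prime to $p$. ∎

## 3. A lifting lemma

In this section $\mathcal V$ is a valuation ring dominating $O_k$. We assume that it contains an element $s$ with $s^\nu=\pi$, where $\nu\ge3$. Let $P$ be the polynomial ring over $O_k$ with one variable for each element of $\mathcal V$, and let $x_0$ be the variable of $s$. Put
$$I=\mathrm{Ker}(P\to\mathcal V),\qquad J=I+(x_0),\qquad \xi=\pi-x_0^\nu\in I .$$

**Proposition 3.1.** *Given $j\ge0$ and finitely many $\varphi_a\in I$, there are an $O_k$-algebra endomorphism $\sigma$ of $P$ and an element $\xi'\in\xi+JI$ such that $\sigma\equiv\mathrm{id}\bmod I$ and $\sigma(\varphi_a)\in J^jI+(\xi')$ for all $a$.*

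We use two facts about an extension $\mathcal V_1\subset\mathcal V_2$ of valuation rings whose fraction fields have characteristic zero ([GR, §6.5]). Its cotangent complex has homology only in degree $0$. If $\mathrm{Frac}(\mathcal V_1)$ is algebraically closed, then $\Omega^1_{\mathcal V_2/\mathcal V_1}$ is torsion-free. We also use Fontaine's isomorphism $\Omega^1_{O_{\bar k}/O_k}\simeq\bar k/O_{\bar k}$ of $O_{\bar k}$-modules [Fo].

**Lemma 3.2.** *Put $\Omega=\Omega^1_{\mathcal V/O_k}$. Its $s$-torsion $\Omega[s]$ is generated by $\nu s^{\nu-2}ds$. In particular $\Omega[s]\subset s\Omega$.*

*Proof.* Extend $\mathcal V$ to a valuation ring $\bar{\mathcal V}$ of an algebraic closure. By the first fact we have inclusions
$$\Omega^1_{O_k[s]/O_k}\otimes\bar{\mathcal V}\subset\Omega\otimes\bar{\mathcal V}\subset\Omega^1_{\bar{\mathcal V}/O_k}.$$
By the second, the torsion of the last module is $\Omega^1_{O_{\bar k}/O_k}\otimes\bar{\mathcal V}$. So its $s$-torsion is isomorphic to $\bar{\mathcal V}/s$. The element $\nu s^{\nu-2}ds$ has annihilator exactly $(s)$, and is therefore a generator. We conclude by faithful flatness. ∎

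*Proof of Proposition 3.1.* Put $\mathcal L=\Omega^1_{P/O_k}\otimes\mathcal V$. The sequence $0\to I/I^2\to\mathcal L\to\Omega\to0$ is exact. By the snake lemma and Lemma 3.2, the kernel of $d:I/JI\to\mathcal L/s$ is generated by $\xi$. So $d$ is injective on $Q:=I/(JI+(\xi))$.

The submodule of $\mathcal L$ generated by the $d\varphi_a$ has the form $\bigoplus c_l\mathcal Ve_l$, where the $e_l$ are part of a basis. If $s\nmid c_l$, then the image of $e_l$ in $\Omega$ lies in $\Omega[s]\subset s\Omega$. In that case $e_l\equiv d\psi_l\bmod s$ for some $\psi_l\in I$. Define a linear map $\lambda:\mathcal L/s\to Q$ by sending these $e_l$ to $\psi_l$ and all other basis vectors to $0$. Then $d\lambda(d\varphi_a)=d\varphi_a$ in $\mathcal L/s$, whence $\lambda(d\varphi_a)=\varphi_a$ in $Q$.

For each variable $x$, choose a lift $g_x\in I$ of $\lambda(dx)$, and put $\tau(x)=x-g_x$. By Taylor's formula,
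$$\tau(\varphi_a)\in JI+(\xi).\tag{3.1}$$
Note that $\tau$ preserves $I$ and $J$, and that $\tau(\xi)\in\xi+JI$.

We now use induction on $j$, the case $j=0$ being trivial. Suppose that $\sigma(\varphi_a)=\xi'h_a+\sum_b G_{ab}\varphi'_b$ with $G_{ab}\in J^j$ and $\varphi'_b\in I$. Choose $\tau$ satisfying (3.1) for the $\varphi'_b$. Then $\tau(\xi')\in\xi+JI$, and
$$\tau\sigma(\varphi_a)\in(\tau\xi')+J^j\xi+J^{j+1}I=(\tau\xi')+J^{j+1}I .$$
So the pair $(\tau\sigma,\tau\xi')$ works for $j+1$. ∎

## 4. Regular charts for integral points

We return to the variety $V$ of dimension $d$. Put
$$n=d+1,\qquad l=(n+1)!,\qquad \rho=l^n,\qquad \nu=2\rho .$$

**Proposition 4.1.** *There is an integer $c(d)$, depending only on $d$, with the following property. Let $y_i\in V(L_i)$, $i\geq 1$, be points over finite extensions of $k$ whose residue fields $F_i$ have cardinality tending to infinity. Then there exist a regular integral affine scheme $W$, flat and of finite type over $O_k$, and a morphism $W_k\to V$, such that infinitely many $y_i$ lift to $W(O_{L_i'})$ for some extension $L_i'/L_i$ of degree $\le c(d)$. If $d\ge3$ and $p>\rho$, these degrees can be taken prime to $p$.*

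By a *bounded extension* we mean the replacement of the $L_i$ by extensions whose degree is bounded in terms of $d$. After a first bounded extension, every $L_i$ contains a $\nu$-th root $s$ of $\pi$.

Let $e_i$ be the ramification index of $L_i/k$. Choose $F_i$-isomorphisms $O_{L_i}/\pi\simeq F_i[[t]]/t^{e_i}$. Fix a non-principal ultrafilter on the indices, and let $\mathcal O$, $\mathcal O^\flat$ and $F$ be the ultraproducts of the $O_{L_i}$, the $F_i[[t]]$ and the $F_i$. Then $\mathcal O$ and $\mathcal O^\flat$ are henselian valuation rings, $(\mathcal O^\flat,F)$ is as in §1, and
$$\mathcal O/\pi\simeq\mathcal O^\flat/\varpi,\qquad\varpi=(t^{e_i})_i .\tag{4.1}$$

Every finite extension of $\mathcal O^\flat$ is matched, compatibly with (4.1), by extensions of the $L_i$ of the same degree. Indeed, it is an ultraproduct of discrete valuation rings $F_i[[t]][X]/(g_i)$ with $g_i$ monic. Lift $g_i\bmod t^{e_i}$ to a monic polynomial $\tilde g_i$ over $O_{L_i}$. Since $e_i\ge2$, the ring $O_{L_i}[X]/(\tilde g_i)$ is local with principal maximal ideal. So it is a discrete valuation ring.

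**Lemma 4.2.** *Let $a_\alpha\in\mathcal O$ be finitely many elements generating a field of transcendence degree $\le d$ over $k$. After a bounded extension, there are $a_\alpha^\flat\in\mathcal O^\flat$ which generate a field of transcendence degree $\le n$ over $F$ and satisfy $a_\alpha^\flat\equiv a_\alpha\bmod s^2$ under (4.1).*

*Proof.* The quotient $\hat{\mathcal O}=\mathcal O/\bigcap_j\pi^j\mathcal O$ is a valuation ring, with valuation $v$ say. The same construction, applied to the maximal unramified subextensions of the $L_i$, gives a subring $O_F\subset\hat{\mathcal O}$. This is a complete discrete valuation ring with uniformizer $\pi$ and residue field $F$.

Let $A_m\subset\hat{\mathcal O}[1/\pi]$ be the $O_F[1/\pi]$-span of the monomials of degree $\le m$ in the $a_\alpha$. For large $m$, its dimension is a polynomial in $m$ of degree $\le d$. For $0\neq w\in A_m$ put
$$W_w=\{x\in A_m:v(x)\ge v(w)\},\qquad W_w^+=\{x\in A_m:v(x)>v(w)\}.$$
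These modules are $\pi$-adically separated and $O_F$ is complete, so they are lattices in $A_m$. They form a chain, and $W_w/W_w^+$ has length one. Hence $v$ takes exactly $\dim A_m$ values on $A_m\smallsetminus0$ modulo $\mathbb Zv(\pi)$.

Let $R_w$ be the localization of $O_F[W_w/w]$ at the maximal ideal $\mathfrak m$ generated by $W_w^+/w$. It contains the $a_\alpha$ if $w\in A_{m-1}$. Write $W_w^l\subset A_{lm}$ for the lattice spanned by the $l$-fold products of elements of $W_w$. Division by $w^l$ gives a surjection
$$W_w^l/(W_w^+)^l\longrightarrow R_w/\mathfrak m^l .$$
As $v(w)$ runs through one period, the lengths on the left add up to the length of $W_w^l/\pi^lW_w^l$, which is $l\dim A_{lm}$. The ratio $l\dim A_{lm}/\dim A_{m-1}$ has a limit $\le l^n=\rho$. So for large $m$ there is $w\in A_{m-1}$ such that $R=R_w$ satisfies
$$\mathrm{length}(R/\mathfrak m^l)\le \rho<\binom{l+n}{n+1}=\sum_{j<l}\binom{j+n}{n}.$$
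Thus for some $j<l$ the ideal $\mathfrak m^j$ has fewer than $\binom{j+n}n$ generators. Since the residue field is infinite, the theorem of Eakin and Sathaye [ES] then gives $u_1,\dots,u_n\in\mathfrak m$ with $\mathfrak m^j=(u_1,\dots,u_n)\mathfrak m^{j-1}$. So $R/(u_1,\dots,u_n)$ has length $\le\rho$.

It follows that the henselization of $R/\pi$ is generated, as a module over $\Lambda=F\{U_1,\dots,U_n\}$ with $U_j\mapsto u_j$, by at most $\rho$ elements $z_\beta$. Each $z_\beta$ is a root of a monic polynomial $h_\beta$ over $\Lambda$ of degree $\le\rho$. Write $a_\alpha=\sum c_{\alpha\beta}z_\beta$ with $c_{\alpha\beta}\in\Lambda$.

This henselization maps to $\mathcal O/\pi$. Lift the images of the $u_j$ and the $z_\beta$ to $\mathcal O^\flat$. We get a map $\Lambda\to\mathcal O^\flat$, and $h_\beta(z_\beta)\in\varpi\mathcal O^\flat$. So $h_\beta$ has a root $z_\beta^\flat$, in an extension of degree $\le\rho$, such that $\varpi$ divides $(z_\beta-z^\flat_\beta)^\rho$. Since $\nu=2\rho$, this means that $z_\beta^\flat\equiv z_\beta\bmod s^2$. Adjoin these roots, and put $a_\alpha^\flat=\sum c_{\alpha\beta}z_\beta^\flat$. These elements are algebraic over the image of $\Lambda$. ∎

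*Proof of Proposition 4.1.* **Step 1: the equations.** Since $V$ is projective, the $y_i$ define a point of $V$ over the local ring $\mathcal O[1/\pi]$. It lies in an open subset
$$\mathrm{Spec}\,k[x_1,\dots,x_m]/(\varphi_1,\dots,\varphi_r)\subset V$$
on which an $r\times r$ Jacobian minor $\Delta$ is invertible. After scaling, the $\varphi_a$ have coefficients in $O_k$ and the point has coordinates $y\in\mathcal O^m$. Write $\Delta(y)y'=\pi^c$ with $y'\in\mathcal O$ and $c\ge1$.

Apply §3 to $\mathcal V=\mathcal O\cap k(y,s)$, letting $x=(x_1,\dots,x_m)$ and $x'$ be variables of $P$ mapping to $y$ and $y'$. We use Proposition 3.1 with $j=2c\nu$, for the elements
$$\varphi_1,\dots,\varphi_r,\qquad \Delta x'-\pi^c,\qquad\xi .\tag{4.2}$$
There are a polynomial subring $P_0\subset P$ in finitely many variables $x_\alpha$ and an ideal $I_0=(\psi_1,\dots,\psi_q)\subset I\cap P_0$ such that, with $J_0=I_0+(x_0)$, the following hold:

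- $\sigma$ moves each of $x_0,x_1,\dots,x_m,x'$ by an element of $I_0$;
- $\xi'\in\xi+J_0I_0$;
- $\sigma$ maps the elements (4.2) into $J_0^j+(\xi')$.

**Step 2: a smooth algebra.** Apply Lemma 4.2 to the images $a_\alpha\in\mathcal V$ of the $x_\alpha$, where $a_0=s$. Since $\psi_b(a)=0$, each $\psi_b(a^\flat)$ is divisible by $a_0^\flat$. Apply Theorem 2.1 to the $F$-algebra generated by the $a_\alpha^\flat$ and the $\psi_b(a^\flat)/a_0^\flat$.

The resulting ring is a filtered colimit of smooth $\mathbb F$-algebras. So after a bounded extension we obtain a smooth $\mathbb F$-algebra $S$, a map $S\to\mathcal O^\flat$, and elements $a_\alpha^\flat\in S$ with $\psi_b(a^\flat)\in a_0^\flat S$.

After localizing, lift $S$ to a smooth $O_k$-algebra $\tilde S$, and lift the $a_\alpha^\flat$ to $\tilde a_\alpha\in\tilde S$. By Hensel's lemma, the map $S\to\mathcal O/\pi$ lifts to $\tilde S\to\mathcal O$. The image of $\tilde a_\alpha$ is congruent to $a_\alpha$ modulo $s^2$. Introduce new variables $w_\alpha$, and map $P_0\to\tilde S[w_\alpha]$ by $x_\alpha\mapsto\tilde a_\alpha+\tilde a_0^2w_\alpha$. We can choose the images of the $w_\alpha$ in $\mathcal O$ so that $x_\alpha$ goes exactly to $a_\alpha$.

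Let $(\mathcal S,\mathfrak p)$ be the localization of $\tilde S[w_\alpha]$ at the preimage of the maximal ideal of $\mathcal O$. Then $x_0\mathcal S=\tilde a_0\mathcal S$ and $I_0\mathcal S\subset(x_0,\pi)$.

**Step 3: the chart.** Put $\mathcal B=\mathcal S/(\xi')$. This ring maps to $\mathcal O$ because $\xi'\in I$. It is regular, since $\xi'\equiv\pi\bmod\mathfrak p^2$ and $\mathcal S/\pi$ is regular.

In $\mathcal B$ we have $\pi\in(x_0,\pi)^2$. Hence $\pi\in(x_0)$ and $J_0\mathcal B=(x_0)$. Let $\mathfrak a$ be the kernel of $\mathcal B\to\mathcal O$. It is a prime ideal which contains $I_0$ but neither $x_0$ nor $\pi$. So $I_0\mathcal B\subset x_0\mathfrak a$, and $\sigma(x_0)$ is a unit multiple of $x_0$.

Modulo $x_0^j$ we have
$$\sigma(x_0)^\nu\equiv\pi,\qquad \Delta(\sigma x)\,\sigma(x')\equiv\pi^c,\qquad\varphi_a(\sigma x)\equiv0 .$$
The first congruence gives $(x_0^j)=(\pi^{2c})$. The second then shows that $\Delta(\sigma x)$ divides $\pi^c$. Since $\varphi_a(\sigma x)\in\mathfrak a$, the third gives $\varphi_a(\sigma x)\in\Delta(\sigma x)^2\mathfrak a$.

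By Newton's lemma, the $\varphi_a$ have a common zero in the henselization $\mathcal B^h$ whose image under $\mathcal B^h\to\mathcal O$ is $y$. Spreading out, we obtain a regular integral affine scheme $W$, flat and of finite type over $O_k$, a morphism $W_k\to V$, and a point of $W(\mathcal O)$ above $y$. As $W$ is of finite presentation, this point comes from points of $W(O_{L_i})$ above $y_i$, for all $i$ in a set of the ultrafilter.

We have extended the $L_i$ by adjoining $s$, by adjoining at most $\rho$ roots of polynomials of degree $\le\rho$, and by using Theorem 2.1 in dimension $\le n$. So the total degree is bounded in terms of $d$. For $n\ge4$ we have $b_n\le(n+2)(B+3)^3\le 2(n+2)l^3\le\rho$, and the prime factors of $\nu$ are at most $n+1$. Hence all these degrees can be taken prime to $p$ when $d\ge3$ and $p>\rho$. ∎

## 5. A moving lemma

**Proposition 5.1.** *Let $W$ be a regular integral affine scheme, flat and of finite type over $O_k$, with a morphism $W_k\to V$. There is an integer $e$ such that $[y]\in \mathrm R_e(V)$ for every finite $L/k$ and every $y\in V(L)$ which lifts to $W(O_L)$.*

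*Proof.* Replace $W$ by $W\times\mathbb A^1$. As $O_L$ is monogenic over $O_k$, we may assume that the lift is a closed immersion $Z=\mathrm{Spec}\,O_L\hookrightarrow W$. Let $r$ be the relative dimension of $W$. Since $Z$ and $W$ are regular, $Z$ is locally defined by $r$ equations.

Fix, independently of $Z$, an integral compactification $\bar W\subset\mathbb P^M_{O_k}$ such that $W_k\to V$ extends to $\bar W_k$. This can be arranged by blowing up a centre disjoint from $W$. Let $Y$ be the special fibre, let $\mathfrak n$ be its nilradical, and choose $b$ with $\mathfrak n^b=0$.

Choose $a$ such that $\mathcal I_Z(a-1)$ is globally generated. By Bertini's theorem, $r$ general elements of $H^0(\mathcal I_Z(a))\otimes\bar{\mathbb F}$ have two properties. First, their lifts generate $\mathcal I_Z(a)$ near $Z$. Second, they cut $Y_{\rm red}\smallsetminus Z$ transversally in finitely many smooth points. A dense open subset of an affine space has rational points over every large finite field. So such sections exist over $O_{k'}$ for every unramified extension $k'/k$ of large degree.

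Their zero scheme is $Z_{O_{k'}}\sqcup Z'$, with $Z'$ finite over $O_{k'}$. At a closed point $z\in Z'$, transversality says that $\mathfrak n$ generates the maximal ideal of $\mathcal O_{Z',z}/\pi$. This ring therefore has length at most $e_0=\binom{M+b}{M}$. So $\mathcal O_{Z',z}$ is generated by $e_0$ elements as a module over an unramified extension of $O_k$. Hence all points of the generic fibre of $Z'$ have ramification index $\le e_0$.

Let $\theta\in\mathrm{CH}_0(V)$ be the image of $c_1(\mathcal O(1))^r\cap[\bar W_k]$. We have shown that
$$[k':k]\,\big([y]-a^r\theta\big)\in \mathrm R_{e_0}(V).$$
Using two consecutive degrees $[k':k]$, we get $[y]-a^r\theta\in\mathrm R_{e_0}(V)$. Now take $e\ge e_0$ with $\theta\in\mathrm R_e(V)$. ∎

## 6. Points of bounded ramification

**Proposition 6.1.** *For every smooth projective $k$-scheme $V$ and every $e$, there is $\delta$ with $\mathrm R_e(V)\subset\mathrm{CH}_0(V)_{\le\delta}$.*

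*Proof.* **Step 1: reduction to $e=1$.** A closed point of ramification index $\le e$ defines a point, over an unramified extension of $k$, of the Hilbert scheme $H$ of subschemes of $V$ of length $\le e$. By Hironaka's theorem and noetherian induction, there are a smooth projective $V'$ and a morphism $V'\to H$ which is surjective on points over every field. The universal subscheme induces a map $\mathrm{CH}_0(V')\to\mathrm{CH}_0(V)$. The image of $\mathrm R_1(V')$ contains $\mathrm R_e(V)$, and the image of $\mathrm{CH}_0(V')_{\le\delta}$ lies in $\mathrm{CH}_0(V)_{\le e\delta}$.

So we may assume that $e=1$. By induction on the degree, it suffices to show that an unramified point $x$ of large degree $m$ is rationally equivalent to an integral combination of unramified points of degree $<m$. Below, $c$ and all implied constants depend only on $V$.

**Step 2: a curve through $x$.** By Néron's smoothening [BLR, 3.1, Theorem 3], there are finitely many smooth affine $O_k$-schemes $U$, with $U_k$ open in $V$, such that every unramified point extends to an integral point of one of them. We may assume that each $U$ has an étale map to some $\mathbb A^r_{O_k}$, with fibres of degree $\le c$.

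Write $O_{k(x)}=O_k[\theta]$, and express the image of $x$ in $\mathbb A^r$ by polynomials in $\theta$ of degree $<m$. These define a map $\mathbb A^1\to\mathbb A^r$. The pair $(x,\theta)$ embeds $\mathrm{Spec}\,O_{k(x)}$ in $U\times_{\mathbb A^r}\mathbb A^1$, which is étale over $\mathbb A^1_{O_k}$.

Take a normal projective compactification of the component containing this point. Contract the components of its special fibre which do not meet the closure of $x$ ([BLR, 6.7, Theorem 1]). We obtain a normal projective curve $\mathcal C/O_k$, smooth along the closure of $x$, with a morphism $\mathcal C_k\to V$. Its special fibre $\Gamma$ is irreducible and generically reduced. It has no embedded points, so it is integral.

By Bézout's theorem, $\mathcal C_k$ is birational to a curve of degree $O(m^r)$. The constant field $\mathbb F_Q$ of the normalization $\tilde\Gamma$ has degree $\le c$ over $\mathbb F$. By constancy of the Euler characteristic, $h^1(\Gamma,\mathcal O)=O(m^{2r})$. The genus of $\tilde\Gamma$ and the degree of the conductor $\mathfrak c$ of $\tilde\Gamma\to\Gamma$ are therefore $O(m^{2r})$ as well.

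**Step 3: generators on the special fibre.** Call a closed point of $\Gamma$ *small* if it is smooth and has degree $<m$ over $\mathbb F$. Suppose that $m/2c\le j<m/c$. Then every $\mathbb F_{Q^j}$-point of $\tilde\Gamma\smallsetminus\mathfrak c$ lies over a small point. By Weil's theorem, the number of these points is $Q^j+O(m^{2r}Q^{j/2})$.

Let $\psi$ be a character of finite order of $\mathrm{Pic}(\Gamma)$ which is trivial on the small points. Regard it as a ray class character of $\tilde\Gamma$ modulo $\mathfrak c$. If it did not factor through the degree, its sum over these points would be $O(m^{2r}Q^{j/2})$, again by Weil's theorem. For large $m$ this is impossible, since every term equals $1$. So $\psi$ factors through the degree. Using two consecutive values of $j$, we find that $\psi$ is trivial.

As $\mathrm{Pic}(\Gamma)$ is finitely generated, it is generated by the small points. Moreover the sum $D$ of all small points has degree exponential in $m$. Hence $H^1(\Gamma,\mathcal O(D))=0$ for large $m$.

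**Step 4: lifting.** Lift each small point to a divisor on $\mathcal C$ which is finite étale over $O_k$. By Step 3 there is an integral combination $D'$ of these lifts such that $\mathcal O(\overline{\{x\}}+D')$ restricts to $\mathcal O(D)$ on $\Gamma$. Since $H^1(\Gamma,\mathcal O(D))=0$, the section defining $D$ lifts to $\mathcal C$. The divisor $D''$ of the lift is finite and flat over $O_k$ with special fibre $D$, so it is étale. Thus $[x]=[D''_k]-[D'_k]$ is a combination of unramified points of degree $<m$. ∎

## 7. Proof of main theorem

We prove Theorem 0.4 with $N=N_d:=c(d)!$. By Proposition 6.1, it suffices to find $e$ with $N\cdot\mathrm{CH}_0(V)\subset\mathrm R_e(V)$.

Suppose that there is no such $e$. Then for each $i$ there is a point $y_i\in V(L_i)$ with $N[y_i]\notin\mathrm R_i(V)$. Extending $L_i$ multiplies $[y_i]$ by the degree of the extension. So the same property holds over at least one of the unramified extensions of $L_i$ of degrees $i$ and $i+1$. We may thus assume that the cardinalities of the residue fields tend to infinity.

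Propositions 4.1 and 5.1 now give an integer $e$ such that, for infinitely many $i$,
$$[L_i':L_i]\cdot[y_i]\in\mathrm R_e(V)\qquad\text{with}\qquad[L_i':L_i]\le c(d).$$
For such an index $i\ge e$ we get $N[y_i]\in\mathrm R_i(V)$, a contradiction.

If $d\ge3$ and $p>\rho=((d+2)!)^{d+1}$, the degrees $[L'_i:L_i]$ can be taken prime to $p$. The same argument then applies with $N$ equal to the prime-to-$p$ part of $c(d)!$.

If $d\le2$, then $V$ has a regular proper flat model by [CP]. Whenever such a model exists, we can apply Proposition 5.1 to the members of a finite affine cover and take $N=1$. This completes the proof. ∎

## 8. Applications of main theorem

In this section we prove Theorem 0.2 and Corollary 0.3. We need two lemmas, both proved with the following coordinates.

Given $x_0\in V(k)$, take a general linear projection $\phi:V\to\mathbb P^d$. It is finite, and étale at $x_0$. Take general affine coordinates $t_1,\dots,t_d$ centred at $\phi(x_0)$. They identify a neighbourhood $U$ of $x_0$ in $V(k)$ with a polydisc. By Bertini's theorem, $C_\ell=\phi^{-1}(\ell)$ is a smooth geometrically connected curve for every line $\ell$ close to a coordinate axis. The Jacobians of the smooth curves $C_\ell$ form an abelian scheme $\mathcal J$.

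The first lemma is well known.

**Lemma 8.1.** *For all $n$ and $\delta$, the image of $\mathrm{CH}_0(V)_{\le\delta}$ in $\mathrm{CH}_0(V)/n$ is finite.*

*Proof.* Multiplication by $n$ on $\mathcal J$ is étale, so $n\mathcal J(k)$ is a neighbourhood of the zero section. Hence $[x]-[x']$ is divisible by $n$ if $x$ and $x'$ are close to $x_0$ and differ in only one coordinate. So $V(k)\to\mathrm{CH}_0(V)/n$ is locally constant. The same holds over each of the finitely many extensions $L/k$ of degree $\le\delta$, and each $V(L)$ is compact. ∎

**Lemma 8.2.** *Every homomorphism $\chi:A_0(V)\to\mathbb Z_p$ vanishes on $T(V)$.*

*Proof.* Let $z\in T(V)$. Choose a finite extension $L/k$ with $V(L)\neq\emptyset$ over which $z$ becomes $\sum n_i[x_i]$ with $x_i\in V(L)$. Put $V'=\mathrm{Res}_{L/\mathbb Q_p}V_L$. The same sum defines an element of $T(V')$, whose image under
$$\mathrm{CH}_0(V')\to\mathrm{CH}_0(V'_L)\to\mathrm{CH}_0(V_L)\to\mathrm{CH}_0(V)$$
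is $[L:k]z$. So we may assume that $k=\mathbb Q_p$ and that $z$ is supported on rational points.

Fix $x_0\in V(k)$ and put $f(x)=\chi([x]-[x_0])$. Let $C\subset V$ be a smooth projective connected curve with a rational point, and let $J_C$ be its Jacobian. The subgroups $p^rJ_C(k)$ are open, so $\chi$ is continuous on $J_C(k)$. It therefore agrees there with the abelian logarithm $\log_{\omega_C}$ of a regular $1$-form $\omega_C$ on $C$. We show that the forms $\omega_C$, for $C\ni x_0$, come from a single form on $V$.

*The function $f$ is locally analytic near $x_0$.* We prove by induction on $j$ that it is locally analytic in $t_1,\dots,t_j$ when the other coordinates are fixed. Write $t=(t_j,t')$ and work near a point $a\in U$, with $U$ small. The logarithm of $\mathcal J$ is analytic near the zero section. Hence
$$f(t)=\sum_{\alpha=0}^gc_\alpha(t')\,I_\alpha(t),$$
where $I_0=1$ and $I_1,\dots,I_g$ are a basis of abelian integrals on the curves in the $t_j$-direction. The $I_\alpha$ are analytic in $t$, and they are linearly independent as functions of $t_j$ when $t'=a'$. Choose $\tau_0,\dots,\tau_g$ such that the matrix $(I_\alpha(\tau_\beta,a'))$ is invertible. Near $a'$, the $c_\alpha(t')$ are then combinations of the $f(\tau_\beta,t')$ with analytic coefficients. This gives the induction step.

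Shrink $U$ so that $f$ and all regular functions on $\phi^{-1}(\mathbb A^d)$ are given on $U$ by convergent power series.

*The form $df$ is rational.* Let $c\in U$. Consider the lines $\lambda\mapsto c+\lambda w$ with $w=(1,w_2,\dots,w_d)$. The curve above the generic such line is defined over $k(w)$ and has function field $k(V)$. The series
$$\partial_\lambda f(c+\lambda w)\,d\lambda\in k[w][[\lambda]]\,d\lambda$$
specializes, for a Zariski dense set of $w$, to the expansion of a regular form. Lying in the span of the expansions of a basis of regular forms is expressed by the vanishing of minors. So the series is itself the expansion of a regular form on the generic curve.

It follows that $\sum_j(t_j-c_j)\partial_jf$ agrees near $c$ with a rational function on $V$. By the identity theorem this holds on all of $U$. Varying $c$, we see that each $\partial_jf$ is rational. Thus $df$ is a rational $1$-form $\omega$ on $V$.

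*Conclusion.* The form $\omega$ is regular at $x_0$, and it restricts to $\omega_C$ on every curve $C$ as above through $x_0$. If $\omega$ had a polar divisor, its restriction to a general complete intersection curve of high degree through $x_0$ would have a pole. So $\omega$ is regular, and it comes from $\mathrm{Alb}_V$. The homomorphisms $\chi$ and $\log_\omega\circ\,\mathrm{alb}$ agree on $J_C(k)$ for all $C\ni x_0$. Every $x_i$ lies on such a curve. Hence $\chi(z)=0$. ∎

*Proof of Theorem 0.2.* Put $G=A_0(V)$ and $T=T(V)$. Let $N$ be an integer with $N\cdot\mathrm{CH}_0(V)\subset\mathrm{CH}_0(V)_{\le\delta}$, as in Theorem 0.4, and let $q$ be its $p$-part.

Since $\mathrm{CH}_0(V)\simeq G\oplus\mathbb Z$, Lemma 8.1 shows that $qG/pqG$ is finite. The $p$-adic completion of $qG$ is therefore a finitely generated $\mathbb Z_p$-module. By Lemma 8.2, the image of $qT$ in this module is torsion, hence finite. So the image of $qT$ in $G/p^r$ has order bounded independently of $r$.

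For $n$ prime to $p$, the order of $G/n$ is bounded by the theorem of Saito–Sato and Colliot-Thélène recalled in the introduction. For any $n$, the kernel of $T/n\to G/n$ is a quotient of $(G/T)[n]\subset\mathrm{Alb}_V(k)[n]$. Its order is bounded by Mattuck's theorem [Ma]. Altogether, the order of $q(T/nT)$ is bounded independently of $n$.

Hence there is an integer $n_0\geq 1$ with $n_0T\subset nT$ for all $n$. The group $D=n_0T$ is then divisible, and $T\simeq D\oplus T/n_0T$. The group $T/n_0T$ has finite exponent, so it is a direct sum of cyclic groups. Since $q(T/n_0T)$ is finite, all but finitely many of the summands are killed by $q$. Let $\Psi$ be the sum of the summands killed by $q$, and let $\Phi$ be the sum of the others. If $N$ is prime to $p$, then $q=1$ and $\Psi=0$. ∎

*Proof of Corollary 0.3.* The finiteness of $N_d\cdot(\mathrm{CH}_0(V)/n)$ follows from Theorem 0.4 and Lemma 8.1. For $p>((d+2)!)^{d+1}$, the same results show that $\mathrm{CH}_0(V)/p^r$ is finite for all $r$. The case of $n$ prime to $p$ is covered by [SS] and [CT3].

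If $V$ is rationally connected, then $A_0(V)=T(V)$, and this group has finite exponent by [CT2, Proposition 11]. So $D=0$ in Theorem 0.2, which gives the remaining assertions. ∎
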